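\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mcY}{\mathcal{Y}}
\newcommand{\tY}{\widetilde{Y}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\proj}{Proj}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem*{fmainthm*}{First Main Theorem}
\newtheorem*{smainthm*}{Second Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{defn}[lemma]{Definition}

\title{Smooth Limits of Plane Curves with Prime Gonality}
\author{Claude}
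\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that smooth complex plane curves of degree at least six never specialize to a smooth hyperelliptic curve. More generally, for every prime $p$ we find all degrees $d$ in which smooth plane curves have a smooth limit of gonality $p$. Apart from $d=p+1$ and $d=2p$, the only pairs $(p,d)$ which occur are the pairs of consecutive Fibonacci numbers of odd index, and $(3,8)$.
\end{abstract}

\section*{Introduction}

A smooth plane curve of degree $d\geq 4$ has gonality $d-1$. The locus of such curves is in general not closed in the moduli space of smooth curves, and the gonality may drop in the limit. It is classical that quartics specialize to hyperelliptic curves, and E.\,Griffin \cite{Gri} showed that quintics do as well. The hyperelliptic locus is the deepest stratum of the stratification by gonality, so a first question about the closure of the locus of plane curves is whether it meets this stratum in higher degrees. We know of no answer in the literature which covers all $d$.

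Semicontinuity does not decide the question. Indeed, let $P$ be a Weierstrass point on a hyperelliptic curve of genus $\binom{d-1}{2}$. Then $L=\mcO(dP)$ is a $(d-3)$-th root of the canonical bundle, and its powers have at least as many sections as those of $\mcO(1)$ on a plane curve. Our first result is that the two known examples are nevertheless the only ones.

\begin{fmainthm*}[Theorem \ref{thm:first}]
Smooth plane curves of degree $d\geq 4$ have a smooth hyperelliptic limit if and only if $d=4$ or $d=5$.
\end{fmainthm*}

We place the limit curve in a normal degeneration $Y$ of $\PP^2$ which is not a cone over it. The partial derivatives of the polynomial ring specialize to a derivation of negative degree, and any pencil of small degree on the curve is composed with the family of its orbits. If the degree of the pencil is prime, then $Y$ is rational, and Donaldson's diagonalization theorem forces $Y$ to have exactly the Hilbert function of the plane. A closer study of this Hilbert function leads to a complete list for all primes. Let $F_1=F_2=1$, $F_3=2,\ldots$ be the Fibonacci numbers.

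\begin{smainthm*}[Theorem \ref{thm:second}]
Let $d\geq 4$ and let $p$ be a prime. Smooth plane curves of degree $d$ have a smooth limit of gonality $p$ if and only if $(p,d)$ appears in Table \ref{table}.
\end{smainthm*}

For example, limits of gonality three exist exactly in degrees $4$, $6$ and $8$, and limits of gonality five exactly in degrees $6$, $10$ and $13$.

Non-planar smooth limits in composite degrees go back to S.\,Mori \cite{Mor}. The work closest to ours is that of K.\,DeVleming and D.\,Stapleton \cite{DS}. They construct non-planar limits whose degree is a Markov number, and prove that all smooth limits of septics are planar. Their examples lie on the log terminal degenerations of the plane studied in \cite{Man} and \cite{HP}. The surfaces arising below need not be log terminal.

The numbers in Table \ref{table} are familiar from the classification of rational unicuspidal plane curves with one Puiseux pair \cite{FLMN}, and the existence half of both theorems follows at once from the existence of those curves. What is new is the converse. Our formula for the Hilbert function is a counterpart, for smooth limits, of the theorem of M.\,Borodzik and C.\,Livingston \cite{BL} on the semigroup of a unicuspidal curve.

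Section \ref{sec:prelim} fixes terminology and states the results which we quote. In Section \ref{sec:degen} we construct $Y$ and study its geometry. Section \ref{sec:first} deduces the first main theorem. In Section \ref{sec:second} we determine a Weierstrass semigroup on the limit curve and use it to prove the second.

\begin{table}[ht]
\centering
\begin{tabular}{||c|c|c|l||}
\hline
No. & Gonality $p$ & Degree $d$ & A smooth limit\\
\hline\hline
1 & $p$ & $p+1$ & any smooth plane curve\\ \hline
2 & $p$ & $2p$ & $y^p=x^b+1$, \ $b=4p-1$\\ \hline
3 & $F_{j-2}$ & $F_j$ \ ($j\geq 5$ odd) & $y^p=x^b+1$, \ $b=F_{j+2}$\\ \hline
4 & $3$ & $8$ & $y^p=x^b+1$, \ $b=22$\\ \hline
\end{tabular}
\caption{Smooth limits of plane curves with prime gonality}\label{table}
\end{table}

\section{Preliminaries}\label{sec:prelim}

\subsection{Smooth Limits}

We work over $\CC$. Throughout, $d\geq 4$ and $g=\binom{d-1}{2}$.

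\begin{defn}
A \emph{smooth limit of degree $d$} is a smooth projective curve $C$ whose class in $M_g$ lies in the closure of the locus of smooth plane curves of degree $d$.
\end{defn}

Equivalently, $C$ is the special fiber of a smooth projective family $\mcC\to\Spec O$ whose generic fiber is a curve of degree $d$ in $\PP^2_K$. Here $O$ is the local ring of a smooth complex curve at a point, and $K$ is its fraction field. We denote a uniformizer of $O$ by $t$, and reduction modulo $t$ by a bar. Gonality does not increase under specialization, so $C$ has gonality at most $d-1$.

\begin{lemma}\label{lemma:exist}
For each pair $(p,d)$ in Table \ref{table} with $p$ prime, there is a smooth limit of degree $d$ and gonality $p$.
\end{lemma}
\begin{proof}
The first row is clear. For each other row there is a rational plane curve of degree $d$ whose only singularity is a cusp with the single Puiseux pair $(p,b)$, see \cite[Theorem 1.1]{FLMN}. The curves in rows 3 and 4 are due to H.\,Kashiwara and S.\,Orevkov. In particular $2g=(p-1)(b-1)$.

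Let $h$ be an affine equation of such a curve. In suitable local coordinates at the cusp, $h=y^p-x^b+\cdots$, where the omitted terms have higher weight for the weights $p,b$ of $x,y$. Consider the smoothing $h=t^{pb}$. The blowup with weights $(p,b,1)$ in $(x,y,t)$ adds to the special fiber a component birational to $y^p=x^b+1$, cf.\ \cite{Has}. This curve has genus $g$, so it is the stable limit. It has a map of degree $p$ to $\PP^1$. If it also had one of degree $k<p$, the Castelnuovo--Severi inequality would give $g\leq (p-1)(k-1)$. This is impossible, since $b>2p$.
\end{proof}

\subsection{Surfaces and Four-Manifolds}

For a Weil divisor $D$ on a normal projective surface $Y$, we write $H^i(Y,D)$ for the cohomology of the reflexive sheaf $\mcO_Y(D)$. Intersection numbers of Weil divisors are taken in the sense of Mumford. We will use the following four theorems.

\begin{thm}[{\cite[Theorem 4.a.1]{Gre}}]\label{thm:green}
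A smooth curve of genus $g$ embedded by a complete linear system of degree at least $2g+3$ is projectively normal. Its ideal is generated by quadrics, and the syzygies among these are generated by linear ones.
\end{thm}

\begin{thm}[{\cite[Theorem 3.1]{Ser}}]\label{thm:serrano}
Let $C$ be a smooth irreducible curve on a smooth projective surface. If $C^2>(k+1)^2$, then every morphism $C\to\PP^1$ of degree $k$ extends to the surface.
\end{thm}

\begin{thm}[{\cite[Theorem 5.1]{Sak}}]\label{thm:sakai}
Let $D$ be an ample $\QQ$-Cartier Weil divisor on a normal projective surface $Y$. Then $H^i(Y,K_Y+D)=0$ for $i>0$. Dually, $H^i(Y,-D)=0$ for $i<2$.
\end{thm}

\begin{thm}[\cite{Don}]\label{thm:donaldson}
Let $W$ and $M$ be compact connected oriented smooth four-manifolds with the same oriented boundary, a rational homology sphere. Assume that $W$ is negative definite and $b_2(M)=0$. If $\mathfrak{s}$ is a spin$^c$ structure on $W$ whose restriction to the boundary extends over $M$, then $c_1(\mathfrak{s})^2\leq -b_2(W)$.
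\end{thm}

Indeed, the closed manifold $W\cup(-M)$ is negative definite, so its intersection form is diagonal by \cite{Don}. The first Chern class of a spin$^c$ structure on it is characteristic, and hence has odd coordinates in a diagonal basis.

\section{Degenerations of the Plane}\label{sec:degen}

In this section $C$ is a smooth limit of degree $d$.

\subsection{A Surface Containing the Limit}

Sweeping out the cone degenerates $\PP^2$ to the cone over $C$. We stop this process just before it becomes trivial. The equations used below are the usual ones for extensions of a variety with linear syzygies, cf.\ \cite{Wah97}.

\begin{prop}\label{prop:surface}
There is a flat family $\mcY\subset\PP^n_O$ whose generic fiber is the $d$-uple embedding of $\PP^2_K$, and whose special fiber $Y$ has the following properties. It is a normal surface, it has $C$ as a hyperplane section, and it is not a cone over $C$.
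\end{prop}
\begin{proof}
Extend $\mcO(d)$ to a line bundle on $\mcC$, and let $y_1,\ldots,y_n$ be an $O$-basis of its module of sections $R_1$. Since $d^2\geq 2g+3$, Theorem \ref{thm:green} applies to both fibers of $\mcC\subset\PP^{n-1}_O$. Thus the ideal of $\mcC$ is generated by quadrics $q_1,\ldots,q_m\in O[y]$ whose reductions form a basis of the quadrics through $C$. Moreover, every linear syzygy among the $\bar q_i$ lifts to one among the $q_i$.

Let $f$ be the equation of the generic fiber in $\PP^2_K$, and lift the $y_i$ to forms of degree $d$. Then $y_1,\ldots,y_n,f$ are coordinates for the $d$-uple embedding, and the quadrics containing its image have a basis
$$
Q_i=q_i(y)+f\,\ell_i(y)+c_if^2 ,
$$
with linear forms $\ell_i\in K[y]$ and constants $c_i\in K$.

We claim that if all $\ell_i$ lie in $O[y]$, then all $c_i$ lie in $O$. Let $\sum a_iq_i=0$ be a linear syzygy over $O$. The quadric $f^{-1}\sum a_iQ_i$ vanishes on $\PP^2_K$, so
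$$
\sum a_i\ell_i+f\sum a_ic_i=\sum\mu_iQ_i
$$
for some $\mu_i\in K$. Setting $f=0$ shows that $\mu_i\in O$. Comparing coefficients of $f$ then gives $\sum a_ic_i=\sum\mu_i\ell_i\in O[y]$. If the claim failed, the leading coefficient of $(c_i)$ would be a nonzero vector $(\gamma_i)\in\CC^m$ with $\sum\bar a_i\gamma_i=0$ for every linear syzygy, and hence for every syzygy. The Koszul syzygies would give $\gamma_i\bar q_j=\gamma_j\bar q_i$ for all $i,j$. This is absurd, as $m\geq 2$.

We now choose the coordinates. Let $T$ be the cokernel of
$$
O^n\to R_1^{\oplus m},\qquad \lambda\mapsto(\partial_\lambda q_i)_i .
$$
This map is injective modulo $t$ because $C$ is not a cone, so $T$ is free. The class $[\ell]\in T\otimes K$ of $(\ell_i)$ does not depend on the lifts of the $y_i$, and each of its representatives arises from some choice of lifts. It is nonzero. Otherwise we could arrange that all $\ell_i=0$, and the claim, applied to all rescalings of $f$, would give $c_i=0$. The Veronese surface, being cut out by the $Q_i$, would then be a cone. Rescale $f$ so that $[\ell]$ lies in $T\setminus tT$, and choose the lifts so that $\ell_i\in O[y]$. Then $Q_i\in O[y,f]$.

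Let $\mcY=\proj S$ be the closure of $\PP^2_K$ in these coordinates. Since the $Q_i$ vanish on it, $S/fS$ is the homogeneous coordinate ring of $\mcC$. Thus $f,t$ is a regular sequence, and so is $t,f$. The quotient is the Cohen--Macaulay coordinate ring of $C$. Hence $Y$ is connected and Cohen--Macaulay, with hyperplane section $C$. It is smooth along $C$, so it has finitely many singular points and is normal. Finally, if $Y$ were a cone with vertex $(\lambda:1)$, then $\bar\ell_i=-\partial_\lambda\bar q_i$ for all $i$. This contradicts $[\ell]\notin tT$.
\end{proof}

Let $U$ be the smooth locus of $Y$, and $\mcU=\mcY\setminus\operatorname{Sing}Y$. The bundle $\mcO(1)$ on $\PP^2_K$ extends uniquely to a line bundle $\mcL$ on $\mcU$. Its restriction to $U$ defines a Weil divisor class $L$ on $Y$, and
$$
C\sim dL,\qquad K_Y\sim-3L,\qquad L^2=1 .
$$
For $k\geq0$ the $O$-module $H^0(\mcU,\mcL^k)$ is free of rank $\binom{k+2}{2}$, and its reduction injects into $H^0(Y,kL)$. Therefore
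\begin{equation}\label{eq:lower}
h^0(Y,kL)\geq\binom{k+2}{2}.
\end{equation}
We may also view $\mcY$ as an analytic family over a small disc. The projection is a submersion along $U$, so any relatively compact open subset of $U$ can be moved by an isotopy into a nearby fiber $Y_t\cong\PP^2$. This preserves the orientation and takes $L$ to $\mcO(1)$.

Let $\pi:\tY\to Y$ be the minimal resolution, and $s$ the number of its exceptional curves.

\begin{lemma}\label{lemma:rank}
We have $b_2(\tY)=s+1$. In particular, $D\cdot D'=(D\cdot C)(D'\cdot C)/d^2$ for all Weil divisors $D,D'$ on $Y$.
\end{lemma}
\begin{proof}
The image of $H_2(U,\QQ)$ in $H_2(\tY,\QQ)$ is the orthogonal complement of the exceptional curves. It contains $C$, and the intersection form on it is nondegenerate. Intersection numbers of cycles in $U$ can be computed in $\PP^2$, so this form has rank one.
\end{proof}

\subsection{Fibrations by Affine Lines}

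For the rest of the section, assume that $C$ has a morphism to $\PP^1$ of prime degree $p\leq d-2$. The passage from twisted vector fields to derivations of negative degree in the next proof is as in \cite{Wah83}.

\begin{prop}\label{prop:fibration}
The morphism extends to a $\PP^1$-fibration $\varphi:\tY\to\PP^1$ with the following properties.
\begin{enumerate}
\item Exactly one exceptional curve $\Sigma$ of $\pi$ is horizontal, and it is a section.
\item Each singular fiber has exactly one component which is not exceptional. This component has multiplicity $p$, and meets $C$ transversally in one point.
\end{enumerate}
\end{prop}
\begin{proof}
As $C^2=d^2>(p+1)^2$, an extension $\varphi$ exists by Theorem \ref{thm:serrano}. Let $\Phi$ be a general fiber. Since $\Phi^2=0$, Lemma \ref{lemma:rank} shows that some exceptional curve is horizontal.

The $\mathbb{G}_m$-bundle $\Spec_{\mcU}\bigoplus_{k\in\ZZ}\mcL^k$ is smooth over $O$, with generic fiber $\Aff^3_K\setminus\{0\}$. Multiply the vector field $\partial/\partial x_0$ by the power of $t$ which makes it regular and nonzero on the special fiber. We obtain a nonzero derivation $\partial$ of degree $-1$ of the ring
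$$
A=\bigoplus_{k\geq 0}H^0(Y,kL),\qquad \proj A=Y .
$$
Having negative degree, $\partial$ is locally nilpotent, and so defines a $\mathbb{G}_a$-action on the threefold $\Spec A$. For dimension reasons, a general orbit avoids the origin and the finitely many curves lying over $\operatorname{Sing}Y$. It is not contained in a $\mathbb{G}_m$-orbit, so it gives a nonconstant morphism $\Aff^1\to U$. Let $\Gamma\subset\tY$ be the closure of the image. Elements of $A_d$ restrict to polynomials of degree at most $d$ on the orbit, whence $\Gamma\cdot C\leq d$. By Lemma \ref{lemma:rank},
$$
\Phi\cdot\Gamma\leq\pi_*\Phi\cdot\pi_*\Gamma\leq p/d<1 .
$$
Thus $\Gamma$ is a connected component of a general fiber of $\varphi$. In particular $\Gamma\cong\PP^1$, and $\Gamma\cdot C$ divides $p$. The image of $\Aff^1$ misses at most one point of $\Gamma$, so $\Gamma$ meets the exceptional locus in exactly one point.

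If $\Gamma\cdot C=1$, then $Y$ is swept out by lines through a singular point, contradicting Proposition \ref{prop:surface}. Hence $\Gamma\cdot C=p$, so $\Gamma$ is a whole fiber, and (1) follows.

No fiber consists entirely of exceptional curves. If the fibers have $n_j$ components, then $s+1=b_2(\tY)=2+\sum(n_j-1)$. Hence each fiber has exactly one component $G$ which is not exceptional. Its multiplicity times $G\cdot C$ equals $p$. If the fiber is singular, then $G$ is its only $(-1)$-curve, because $\pi$ is minimal. A singular fiber of a $\PP^1$-fibration with a $(-1)$-curve of multiplicity one always contains a second $(-1)$-curve. So $G$ has multiplicity $p$, and $G\cdot C=1$.
\end{proof}

We keep the notation $\Gamma$ for a general fiber, and write $G_1,\ldots,G_r$ for the components in (2). The same letters denote their images in $Y$. The class group of $Y$ is generated by these curves, and $pG_j\sim\Gamma$ on $Y$. Thus we may write
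\begin{equation}\label{eq:L}
L\sim a_0\Gamma+\sum_{j=1}^r a_jG_j,\qquad 0\leq a_j<p\ \text{ for }j\geq 1 .
\end{equation}

\begin{lemma}\label{lemma:onefiber}
At most one of $a_1,\ldots,a_r$ is nonzero.
\end{lemma}
\begin{proof}
Choose small disjoint discs around the points $\varphi(G_j)$, and let $U_j$ be their preimages in $U$. Consider the Gysin sequence
$$
H^1(U_j\setminus G_j,\FF_p)\to H^0(G_j\cap U,\FF_p)\to H^2(U_j,\FF_p).
$$
The space $U_j\setminus G_j$ is a bundle of affine lines over a punctured disc, and a meridian of $G_j$ winds $p$ times around the puncture. So the first map is zero, and $[G_j]\neq0$ in $H^2(U_j,\FF_p)$.

If $a_j\neq0$, it follows that $U_j$ contains a compact cycle modulo $p$ on which $c_1(L)$ is nonzero. Two such indices would give two disjoint cycles in $\PP^2$, both nonzero in $H_2(\PP^2,\FF_p)$. But two nonzero classes in this group have nonzero intersection number.
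\end{proof}

\subsection{The Hilbert Function}

Next we show that \eqref{eq:lower} is an equality. Donaldson's theorem is applied here in the same way as in the study of rational homology disk smoothings in \cite{SSW}.

\begin{prop}\label{prop:hilbert}
For all $k\geq0$ we have $h^0(Y,kL)=\binom{k+2}{2}$.
\end{prop}
\begin{proof}
The surface $\tY$ is rational, and $H^2(Y,\mcO_Y)=H^0(Y,-3L)^*=0$. By the Leray spectral sequence, $Y$ has rational singularities.

Choose a divisor $D$ on $\tY$ with $\pi_*\mcO(D)=\mcO_Y(kL)$. If $D\cdot E<0$ for an exceptional curve $E$, we may replace $D$ by $D-E$ without changing the direct image. This process stops, since a nonzero local section has finite order along each $E$. So we may assume that $D$ is $\pi$-nef. On the resolution of a rational singularity this implies $R^1\pi_*\mcO(D)=0$, see \cite[Theorem 12.1]{Lip}. Together with Theorem \ref{thm:sakai}, we obtain
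$$
h^0(Y,kL)=\chi(Y,kL)=\chi(\tY,D).
$$
Write $D\equiv k\pi^*L+\alpha$ and $K_{\tY}\equiv-3\pi^*L+\kappa$, with exceptional $\QQ$-divisors $\alpha$ and $\kappa$. Noether's formula and Lemma \ref{lemma:rank} give $K_{\tY}^2=9-s$, so $\kappa^2=-s$. By Riemann--Roch,
\begin{equation}\label{eq:rr}
\chi(\tY,D)=\binom{k+2}{2}+\frac{(2\alpha-\kappa)^2+s}{8}.
\end{equation}

Let $v$ be a singular point of $Y$. Let $W_v\subset\tY$ be the preimage of a small closed conical neighborhood of $v$, and $M_v\subset Y_t$ the Milnor fiber. Both are bounded by the link of $v$. By Proposition \ref{prop:fibration}, the exceptional curves over $v$ form a tree of smooth rational curves, so the link is a rational homology sphere. By Mayer--Vietoris, $H_2(Y_t,\QQ)=\QQ$ is then the direct sum of $H_2(U,\QQ)\neq0$ and the groups $H_2(M_v,\QQ)$. Hence $b_2(M_v)=0$.

Equip $W_v$ and $M_v$ with the spin$^c$ structures of their complex structures, twisted by $\mcO(D)$ and by $\mcO(k)$ respectively. Near the link, the complex structure and the bundle $\mcL^k$ vary continuously with $t$. So the two spin$^c$ structures agree on the boundary. The first has Chern class $2D-K_{\tY}$, which is rationally $2\alpha-\kappa$ on $W_v$. Applying Theorem \ref{thm:donaldson} and summing over $v$, we get $(2\alpha-\kappa)^2\leq-s$. Now combine \eqref{eq:rr} with \eqref{eq:lower}.
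\end{proof}

\section{The First Main Theorem}\label{sec:first}

The case $k=1$ of Proposition \ref{prop:hilbert} already confines $d$ to a short interval.

\begin{prop}\label{prop:interval}
If a smooth limit of degree $d$ has a morphism to $\PP^1$ of prime degree $p\leq d-2$, then $2p\leq d<3p$.
\end{prop}
\begin{proof}
Intersecting \eqref{eq:L} with $C$ gives $d=a_0p+\sum_{j\geq1} a_j$. By Lemma \ref{lemma:onefiber}, $a_0=\lfloor d/p\rfloor$.

Since $L\cdot\Gamma=p/d<1$, a given member of $|L|$ does not meet a general fiber $\Gamma$ inside $U$. Regard a nonzero section of $L$ as a rational function with poles bounded by the right side of \eqref{eq:L}. It has no zeros or poles on $\Gamma\cap U\cong\Aff^1$, so it is pulled back from $\PP^1$. As $a_j<p$ for $j\geq 1$, we find that $h^0(Y,L)=a_0+1$. Proposition \ref{prop:hilbert} now gives $a_0=2$.
\end{proof}

\begin{thm}[First Main Theorem]\label{thm:first}
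Smooth plane curves of degree $d\geq 4$ have a smooth hyperelliptic limit if and only if $d=4$ or $d=5$.
\end{thm}
\begin{proof}
For $p=2$, Proposition \ref{prop:interval} gives $d<6$. Conversely, rows 2 and 3 of Table \ref{table} contain $(2,4)$ and $(2,5)$, and Lemma \ref{lemma:exist} applies.
\end{proof}

\section{Limits of Prime Gonality}\label{sec:second}

\begin{thm}[Second Main Theorem]\label{thm:second}
Let $d\geq 4$ and let $p$ be a prime. Smooth plane curves of degree $d$ have a smooth limit of gonality $p$ if and only if $(p,d)$ appears in Table \ref{table}. In rows 3 and 4, every such limit has a point with Weierstrass semigroup $\langle p,b\rangle$, where $b$ is as in the table.
\end{thm}

Existence is Lemma \ref{lemma:exist}. For the converse, let $C$ be a smooth limit of gonality $p$, with $(p,d)$ not in rows 1 or 2. Then $p\leq d-2$, and Proposition \ref{prop:interval} gives
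$$
2p<d<3p .
$$
We first find the semigroup, and then finish the proof case by case in Section \ref{sec:cases}.

\subsection{The Weierstrass Semigroup}

Since $p\nmid d$, exactly one of $a_1,\ldots,a_r$ in \eqref{eq:L} is nonzero. Let $G$ be the corresponding curve, and $P=G\cap C$. Then
$$
L\sim dG,\qquad C\sim d^2G,\qquad K_Y\sim-3dG .
$$
By Theorem \ref{thm:sakai}, restriction to $C$ gives isomorphisms
\begin{equation}\label{eq:restrict}
H^0(Y,\nu G)\cong H^0(C,\nu P)\qquad\text{for }\nu<d^2 .
\end{equation}
Let $H$ be the Weierstrass semigroup of $C$ at $P$, and $N(k)=\#\{h\in H\ |\ h\leq kd\}$. Proposition \ref{prop:hilbert} becomes
\begin{equation}\label{eq:N}
N(k)=\binom{k+2}{2}\qquad\text{for }0\leq k<d .
\end{equation}
Let $b$ be the smallest element of $H$ not divisible by $p$.

\begin{prop}\label{prop:semigroup}
We have $H=\langle p,b\rangle$ and $pb\geq d^2$.
\end{prop}
\begin{proof}
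At most nine multiples of $p$ lie in $[0,3d]$, while $N(3)=10$. So $b\leq 3d<d^2$. Let $x$ be the pullback under $\varphi$ of a coordinate on $\PP^1$ with its pole at $\varphi(G)$. By \eqref{eq:restrict}, there is $y\in H^0(Y,bG)$ whose restriction to $C$ has a pole of order $b$ at $P$. It is not a function of $x$. Its degree on $\Gamma\cap U\cong\Aff^1$ is at most $bG\cdot\Gamma=bp/d^2\leq3p/d<2$, and hence equals one.

Let $\omega$ be a two-form on $U$ with divisor $-3dG$, and write $dx\wedge dy=J\omega$. The function $J$ is regular on $U\setminus G$ and has no zero on a general fiber, so it is a polynomial in $x$. Its order of pole along $G$ is at most $(p+1+b)-3d\leq p+1<2p$. Thus $\deg J\leq1$.

We claim that $(x,y)$ embeds $C\setminus\{P\}$ in $\Aff^2$. This map is finite, so it suffices to check that it is injective and unramified along each fiber $x=c$.

Suppose first that this fiber of $\varphi$ is smooth. If $J(c)=0$, then $y$ takes a constant value $c'$ on it. The function $(y-c')/(x-c)$ then shows that $b-p\in H$, contrary to the choice of $b$. So $J(c)\neq0$. Hence $(x,y)$ is \'etale along the affine line in which the fiber meets $U$, and $y$ is a coordinate on that line.

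Suppose now that the fiber contains a component $G'$ of multiplicity $p$ as in Proposition \ref{prop:fibration}(2). Near a point of $G'\cap U$ we have $x-c=u^p$ for a local equation $u$ of $G'$, so $dx\wedge dy=pu^{p-1}du\wedge dy$. Thus $J(c)=0$. Since $\deg J\leq 1$, the form $du\wedge dy$ vanishes to order exactly one along $G'$. It follows that $y$ takes a constant value $c'$ on $G'$, and that $y-c'$ vanishes there to order one. The horizontal part of the divisor of zeros of $y-c'$ on $\tY$ is a section of $\varphi$, which cannot meet the multiple component $G'$. So $y-c'$ is a local equation of $G'$ at the point $G'\cap C$, and restricts to a local parameter on $C$. This is the only point of $C$ in the fiber, and the claim is proved.

Consequently the monomials $x^iy^j$ with $i\geq 0$ and $0\leq j<p$ form a basis of the coordinate ring of $C\setminus\{P\}$. Their pole orders $ip+jb$ are distinct, so $H=\langle p,b\rangle$. Moreover, on $C$ there is a relation $y^p=\sum c_{ij}x^iy^j$ involving only basis elements with $ip+jb\leq pb$. The difference of the two sides is a nonzero element of $H^0(Y,pbG)$ vanishing on $C$. By \eqref{eq:restrict}, $pb\geq d^2$.
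\end{proof}

\subsection{Determination of the Degree}\label{sec:cases}

Counting the gaps of $H$ gives
\begin{equation}\label{eq:genus}
(p-1)(b-1)=(d-1)(d-2).
\end{equation}
Set $\tau=p+b-3d$. Then \eqref{eq:genus} can be written in either of the forms
\begin{equation}\label{eq:tau}
pb=d^2+1+\tau,\qquad (p-1)\tau=d^2-3dp+p^2+1 .
\end{equation}
Since $pb\geq d^2$ and $p\nmid d$, we have $\tau\geq0$. Put $\xi=d/p$ and $\beta=b/p$. Then
$$
\beta=\xi^2+\eta,\qquad\text{where}\quad \eta=\frac{\xi^2-3\xi+1+1/p}{p-1}.
$$
For $k<d$ we have $kd<pb$, so the elements $ip+jb\leq kd$ are distinct, and
$$
N(k)=\sum_{0\leq j\leq k\xi/\beta}\bigl(\lfloor k\xi-j\beta\rfloor+1\bigr).
$$
We now distinguish cases according to the size of $\xi$. The first two yield rows 3 and 4 of Table \ref{table}. Each of the others contradicts \eqref{eq:N}.

\begin{enumerate}
\item $\xi<8/3$. At most eight multiples of $p$ lie in $[0,3d]$. Since $N(3)=10$ and $b>p$, we must have $b+p\leq3d$, so $\tau=0$. By \eqref{eq:tau}, $d^2+p^2+1=3dp$. The usual descent $(p,d)\mapsto(3p-d,p)$ for this Markov equation shows that $(p,d)=(F_{j-2},F_j)$ with $j\geq5$ odd. Finally $b=3d-p=F_{j+2}$.

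\item $\xi=8/3$. Then $p=3$, $d=8$ and $b=22$.

\item $\xi\geq11/4$. As $3-\xi\geq1/p$, we have $p\geq5$ and
$$
4\xi-\beta-3=(\xi-1)(3-\xi)-\eta\geq\frac{7}{4p}-\frac{p+1}{p(p-1)}>0 .
$$
Thus $N(4)\geq12+4>15$.

\item $8/3<\xi<11/4$ and $p<29$. The possible pairs $(p,d)$ are
$$
(7,19),\ (11,30),\ (13,35),\ (17,46),\ (19,51),\ (19,52),\ (23,62),\ (23,63).
$$
Only for the first does $p-1$ divide $(d-1)(d-2)$. In that case $b=52$, and $N(7)=20+12+5>36$.
\end{enumerate}

In the remaining cases $8/3<\xi<11/4$ and $p\geq29$, so that $\eta<0.013$. The functions $k\xi-j\xi^2$ are concave, so lower bounds for them need only be checked at the ends of each interval.

\begin{enumerate}
\setcounter{enumi}{4}
\item $19/7\leq\xi<11/4$. For $j=0,1,2$, the numbers $7\xi-j\xi^2$ are at least $19$, $11.6$, $4.1$. Thus $N(7)\geq20+12+5>36$.

\item $2.705\leq\xi<19/7$. For $j=0,\ldots,3$, the numbers $9\xi-j\xi^2$ are at least $24.3$, $17.02$, $9.6$, $2.3$. Thus $N(9)\geq25+18+10+3>55$.

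\item $8/3<\xi<2.705$. Here $\eta<0.237/(p-1)<0.009$. For $j=0,\ldots,6$, the numbers $17\xi-j\xi^2$ are at least
$$
45.3,\quad 38.2,\quad 31.1,\quad 24,\quad 16.7,\quad 9.3,\quad 2.08 .
$$
For $j\neq3$, subtracting $j\eta$ does not change the integer parts of these bounds. We claim that $17\xi-3\beta\geq24$ as well. Let $\varepsilon=3d-8p\geq1$. If $\varepsilon\geq3$, then
$$
17\xi-3\beta-24=\frac{\varepsilon(3-\xi)}{p}-3\eta>\frac{0.885}{p}-\frac{0.711}{p-1}>0 .
$$
Suppose that $\varepsilon\leq2$. By \eqref{eq:genus}, $p-1$ divides $(3d-3)(3d-6)$, and hence divides $(\varepsilon+5)(\varepsilon+2)$. This forces $p=29$, $d=78$ and $b=210$, in which case $17d-3b=24p$. The claim follows, and
$$
N(17)\geq46+39+32+25+17+10+3=172>171 .
$$
\end{enumerate}

This completes the proof of Theorem \ref{thm:second}.\qed

\begin{remark}
The argument does not classify limits of composite gonality. The proof of Proposition \ref{prop:fibration} still shows that every pencil of degree at most $d-2$ on $C$ is composed with the fibration of $\tY$ by orbit closures. However, the base of this fibration may have positive genus, as it does for Mori's covers of plane curves of degree at least three. In that case $Y$ has a singular point whose link is not a rational homology sphere, and the proof of Proposition \ref{prop:hilbert} does not apply.
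\end{remark}

\begin{thebibliography}{FLMN}

\bibitem[BL]{BL} M.~Borodzik and C.~Livingston, \emph{Heegaard Floer homology and rational cuspidal curves}, Forum Math. Sigma \textbf{2} (2014), e28.

\bibitem[DS]{DS} K.~DeVleming and D.~Stapleton, \emph{Smooth limits of plane curves of prime degree and Markov numbers}, J. \'Ec. polytech. Math. \textbf{11} (2024).

\bibitem[Don]{Don} S.~K.~Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. \textbf{26} (1987), 397--428.

\bibitem[FLMN]{FLMN} J.~Fern\'andez de Bobadilla, I.~Luengo, A.~Melle Hern\'andez and A.~N\'emethi, \emph{Classification of rational unicuspidal projective curves whose singularities have one Puiseux pair}, in: Real and Complex Singularities, Trends Math., Birkh\"auser, 2007, 31--45.

\bibitem[Gre]{Gre} M.~Green, \emph{Koszul cohomology and the geometry of projective varieties}, J. Differential Geom. \textbf{19} (1984), 125--171.

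\bibitem[Gri]{Gri} E.~Griffin, \emph{Families of quintic surfaces and curves}, Compositio Math. \textbf{55} (1985), 33--62.

\bibitem[HP]{HP} P.~Hacking and Yu.~Prokhorov, \emph{Smoothable del Pezzo surfaces with quotient singularities}, Compos. Math. \textbf{146} (2010), 169--192.

\bibitem[Has]{Has} B.~Hassett, \emph{Local stable reduction of plane curve singularities}, J. Reine Angew. Math. \textbf{520} (2000), 169--194.

\bibitem[Lip]{Lip} J.~Lipman, \emph{Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES \textbf{36} (1969), 195--279.

\bibitem[Man]{Man} M.~Manetti, \emph{Normal degenerations of the complex projective plane}, J. Reine Angew. Math. \textbf{419} (1991), 89--118.

\bibitem[Mor]{Mor} S.~Mori, \emph{On a generalization of complete intersections}, J. Math. Kyoto Univ. \textbf{15} (1975), 619--646.

\bibitem[Sak]{Sak} F.~Sakai, \emph{Weil divisors on normal surfaces}, Duke Math. J. \textbf{51} (1984), 877--887.

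\bibitem[Ser]{Ser} F.~Serrano, \emph{Extension of morphisms defined on a divisor}, Math. Ann. \textbf{277} (1987), 395--413.

\bibitem[SSW]{SSW} A.~Stipsicz, Z.~Szab\'o and J.~Wahl, \emph{Rational blowdowns and smoothings of surface singularities}, J. Topol. \textbf{1} (2008), 477--517.

\bibitem[Wa83]{Wah83} J.~Wahl, \emph{A cohomological characterization of $\PP^n$}, Invent. Math. \textbf{72} (1983), 315--322.

\bibitem[Wa97]{Wah97} J.~Wahl, \emph{On cohomology of the square of an ideal sheaf}, J. Algebraic Geom. \textbf{6} (1997), 481--511.

\end{thebibliography}

\end{document}
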